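# Finite-Speed Collapse and the Transitivity of Quantum Nonlocality

Claude

*Autonomous unpublished manuscript*

**Abstract:**
The coherent quantum domain picture treats the collapse of the wave function as a physical process that spreads through space at finite speed. It is shown here that, unless detectors respond more slowly as they are moved apart, no such process can account for entangled states, whatever its speed or its nonlinear dynamics. A three-party quantum state is constructed which obeys two exact selection rules, one for parties A and B and one for B and C. Together with the absence of signaling, these rules force the correlations between A and C to have no local part at all. This answers the open question of whether the nonlocality of quantum correlations can be transitive. A finite-speed collapse must break one of the rules in almost every run, however long B waits before measuring. If the collapse is faster than light and obeys the rules for connected pairs, it sends a bit faster than light in a single run, with arbitrarily small error. The construction also shows that a bound entangled state can be fully nonlocal.

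## I. Introduction

How fast does a wave function collapse? Standard quantum theory assigns no speed to the process. Kadin [2006] proposed that a quantum particle is a coherent domain of a real field, held together by a nonlinear self-interaction, and that a measurement rearranges the domain continuously, as a moving wall rearranges a magnet. He suggested that this Coherent Quantum Domain (CQD) picture might also explain entangled states. He did not specify the dynamics, and left open whether a consistent model exists.

The strongest known objections to such a picture come from work on finite-speed "hidden influences" [Bancal, 2012; Barnea, 2013; Li, 2026]. These show that if a superluminal influence reproduces certain quantum probabilities, then some signaling must result. The arguments are statistical, and they condition on the outcomes of parties who measure first. A more direct argument was proposed earlier [Scarani, 2005; Coretti, 2011]. It requires correlations between A and B, and between B and C, which by themselves force A and C to violate a Bell inequality. Whether quantum mechanics contains such correlations has remained open [Chen, 2024].

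The present paper constructs them. The forced nonlocality is maximal, and the only quantum predictions used are that certain pairs of outcomes never occur. The result therefore also applies to a theory that rejects the statistical interpretation of the wave function, as the CQD picture does. For detectors with a fixed response time, it settles Kadin's question in the negative.

Section II defines the class of theories, and Section III reviews what is known about them. Section IV introduces a four-qubit state and derives three of its properties. Section V builds the selection rules from many copies of this state and proves transitivity. Section VI obtains the consequences for collapse, and the last section discusses the limits of the result.

## II. Domains with a Finite Propagation Speed

Consider three stations, operated by Alice, Bob and Charlie. Each either chooses a measurement setting and records an outcome, or stays idle. The outcomes are called $a$, $b$ and $c$, and the speed of light is written $c_0$. Two assumptions define the theories of interest.

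1. *Finite speed.* There is an inertial frame and a finite speed $v\ge c_0$ such that the record made at any event is a function only of a variable $\lambda$ and of those choices that can reach the event at speed at most $v$. The distribution of $\lambda$ does not depend on the choices.

2. *Finite response time.* A measurement gives a definite outcome within a time $\tau$ of the choice of setting. This time may depend on the apparatus, but not on the distances between stations.

Here $\lambda$ contains the initial fields, the microscopic states of the detectors, and any noise in the dynamics. Both deterministic and stochastic self-interactions are thus included. The size of a station can be absorbed into $\tau$.

Two measurements are *connected* if a signal of speed $v$, sent at the end of one, can arrive by the start of the other. Suppose instead that Alice and Charlie choose their settings simultaneously, at a separation $L>v\tau$, while Bob is idle or measures after they finish. Then each of their outcomes is a function of $\lambda$ and the local setting alone. Correlations of this form are called *local* [Bell, 1964].

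The *local fraction* of a correlation $P$ is the largest $p$ such that $P=pP_{\rm loc}+(1-p)P'$, where $P_{\rm loc}$ is local and $P'$ is arbitrary [Elitzur, 1992]. If $p=0$, the correlation is *fully nonlocal*. A three-party correlation is *non-signaling* if the joint statistics of each pair are independent of the setting of the third party.

## III. Hidden Influences and the Transitivity Problem

Two-station experiments can only place a lower bound on $v$, of order $10^4c_0$ [Salart, 2008]. Scarani and Gisin [2005] proposed adding a third station connected to both of the others. The AB and BC correlations should then take their quantum values, while the AC correlation must be local. If no non-signaling distribution has all three properties, every finite $v$ is excluded at once.

Coretti, Hänggi and Wolf [2011] called nonlocality *transitive* when nonlocal AB and BC correlations force a nonlocal AC correlation in every non-signaling extension. They gave an example, but no quantum realization. Chen *et al.* [2024] found that this example is not quantum. They proved transitivity for quantum *states*, where the extension is required to be a density matrix, and left open the problem for correlations (their Definition 2). Only the latter constrains collapse theories, whose predictions need not come from a density matrix.

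The existing theorems take another route. They require the disconnected pair to be local separately for each outcome of the earlier parties. Bancal *et al.* [2012] obtained in this way a four-party inequality with bound $7$ and quantum value about $7.2$. Barnea *et al.* [2013] obtained a three-party inequality with lower bound $-2$ and quantum value $-2.00015$. Li *et al.* [2026] obtained much larger violations: $4+2\sqrt2$ against $6$ with four parties, and $6+4\sqrt2$ against $10$ with five.

The solution below uses a state with a positive partial transpose (PPT). Such a state, if entangled, is "bound entangled": no pure entanglement can be distilled from it. Contrary to a conjecture of Peres, PPT states can exhibit steering [Moroder, 2014] and can violate a Bell inequality by a small amount [Vértesi, 2014]. Here full nonlocality is needed, which to my knowledge has not previously been obtained from a PPT state.

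## IV. A Bound Entangled State with Exact Exclusions

Let Alice and Charlie hold two qubits each. Write $\sigma_0,\dots,\sigma_3$ for $I,X,Y,Z$, and let $W_{\mu\nu}=\sigma_\mu\otimes\sigma_\nu$. Define

$$
\rho=\frac{4-K}{48},\qquad K=\sum_{\mu,\nu=0}^{3}H_{\mu\nu}\,W^A_{\mu\nu}\otimes W^C_{\mu\nu},\qquad
H=\begin{pmatrix}1&1&1&1\\1&1&-1&-1\\-1&1&-1&1\\1&-1&-1&1\end{pmatrix}.\tag{1}
$$

This belongs to a known family of mixtures of products of Bell states [Benatti, 2004].

**Positivity.** *Both $\rho$ and its partial transpose $\rho^{T_C}$ are density matrices of rank six.*

Pair each of Alice's qubits with the corresponding qubit of Charlie. On a Bell state, the four operators $\sigma_\mu\otimes\sigma_\mu$ have eigenvalues $u=(1,\pm1,\pm1,\pm1)$ with product $-1$, and the four Bell states give the four such vectors. The eigenvalues of $K$ are therefore $u^THu'$, with $u$ and $u'$ of this form. For

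$$u'=(1,-1,-1,-1),\quad(1,-1,1,1),\quad(1,1,-1,1),\quad(1,1,1,-1)$$

one finds, respectively,

$$\tfrac12Hu'=(-1,1,-1,1),\quad(1,-1,-1,1),\quad(1,1,1,1),\quad(1,1,-1,-1).$$

Each of these has product $+1$. Hence $\frac12u^THu'$ is a sum of four signs with product $-1$, and $u^THu'=\pm4$.

Partial transposition reverses the sign of $Y\otimes Y$. The eigenvalues of $K^{T_C}$ are thus given by the same expression, with $u$ and $u'$ now of product $+1$. Each such $u'$ is, up to sign, a row of $H$. Since the rows are orthogonal, $Hu'$ has a single nonzero entry $\pm4$, and again $u^THu'=\pm4$.

So $\rho$ and $\rho^{T_C}$ have only the eigenvalues $0$ and $1/6$. Both have unit trace, because $\operatorname{Tr}K=16$.

**Exclusion.** *In each of four bases, every outcome for Charlie excludes one state for Alice.*

Consider the following triples of commuting operators $W$, with the corresponding entries $H_W$ of the matrix $H$.

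| $j$ | Operators $W$ | Signs $H_W$ |
|---|---|---|
| 1 | $XI,\ IX,\ XX$ | $+,+,+$ |
| 2 | $YI,\ IY,\ YY$ | $-,+,-$ |
| 3 | $XY,\ YZ,\ ZX$ | $-,+,-$ |
| 4 | $XZ,\ YX,\ ZY$ | $-,+,-$ |

Triple $j$ has four joint eigenvectors, labeled $s=1,\dots,4$. Their eigenvalues $\eta_W=\pm1$ run over the four sign patterns with a certain fixed product. The signs $H_W$ in each row have product $+1$, so $H_W\eta_W$ is another allowed pattern. Both of

$$\Gamma_{js}=\tfrac14\Big(1+\sum_W\eta_WW\Big),\qquad R_{js}=\tfrac14\Big(1+\sum_WH_W\eta_WW\Big)$$

are therefore rank-one projectors, where the sums run over triple $j$. Distinct Pauli products are orthogonal under the trace, so $\operatorname{Tr}_C[(1\otimes\Gamma_{js})K]=4R_{js}$, and

$$\operatorname{Tr}_C[(1\otimes\Gamma_{js})\rho]=\frac{1-R_{js}}{12}.\tag{2}$$

**Uncertainty.** *For every choice of $s_1,\dots,s_4$,*

$$R_{1s_1}+R_{2s_2}+R_{3s_3}+R_{4s_4}\ \ge\ \frac1{32}.\tag{3}$$

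The matrix $4R_{js_j}$ has Gaussian integer entries. Its diagonal entries are $1$, since each operator in the table has zero diagonal. Twice the first column of $R_{js_j}$ is thus a unit vector $\alpha_j$ spanning its range, and $2\alpha_j$ has Gaussian integer components.

Let $G_{jl}=\langle\alpha_j|\alpha_l\rangle$. For $j\ne l$ the triples are disjoint, so $|G_{jl}|^2=\operatorname{Tr}(R_{js_j}R_{ls_l})=1/4$. Then $4G_{jl}$ is a Gaussian integer of modulus $2$, which means that $2G_{jl}\in\{\pm1,\pm i\}$.

Now expand $\det(2G)$ modulo $1+i$. The diagonal entries are congruent to $0$ and all other entries to $1$. Nine permutations of four objects have no fixed point, so the determinant is congruent to $1$ and cannot vanish. Being a nonnegative integer, it is at least $1$, and $\det G\ge1/16$.

Each $3\times3$ principal minor of $G$ has the form $1-\frac34+2\operatorname{Re}(G_{jl}G_{lm}G_{mj})$, which is at most $\frac12$. Hence $\operatorname{Tr}G^{-1}\le4\cdot\frac12\cdot16=32$, and every eigenvalue of $G$ is at least $1/32$. The operator in Eq. (3) has the same eigenvalues as $G$, which proves the claim.

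Up to a relabeling of outcomes, Eq. (2) gives the same conditional states as the antisymmetric state of two four-level systems. Skrzypczyk *et al.* [2014] observed that the latter is maximally steerable with mutually unbiased bases. The antisymmetric state is not PPT, however, and the PPT property is essential below.

## V. Selection Rules and Transitivity

Take a block of $N=2^{18}$ copies, with state $\rho_N=\rho^{\otimes N}$, which is again PPT. Let $\Omega=\{1,2,3,4\}^N$. Charlie's setting $z\in\Omega$ specifies a basis for each copy, and his outcome $c\in\Omega$ has projector $\Gamma(z,c)=\bigotimes_k\Gamma_{z_kc_k}$. By Eq. (2),

$$\operatorname{Tr}_C[(1\otimes\Gamma(z,c))\rho_N]=12^{-N}\,\Pi(z,c),\qquad \Pi(z,c)=\bigotimes_{k=1}^N(1-R_{z_kc_k}).\tag{4}$$

In a local theory, each $\lambda$ fixes a function $f:\Omega\to\Omega$ giving Charlie's outcome for every setting. The plan is to give Alice one measurement for each $f$, every outcome of which refutes that $f$. Measurements that exclude states go back to Caves *et al.* [2002] and Pusey *et al.* [2012]. Renner *et al.* [2026] linked them to full nonlocality, which they obtained from many copies of any pure entangled state. The first two steps below carry this approach over to the mixed state $\rho$. The third brings in Bob.

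**Amplifying the uncertainty.** *For every $f:\Omega\to\Omega$,*

$$\Big\|\frac1{|\Omega|}\sum_{z\in\Omega}\Pi(z,f(z))\Big\|\le\frac14.\tag{5}$$

Each component $f_k(z)$ may depend on all of $z$, so the average does not factorize. We use the conditioning method of parallel repetition [Raz, 1998; Holenstein, 2009].

Fix a unit vector $\psi$, and let $z$ be uniformly random. For a set $S$ of copies, let $T$ be the list of pairs $(z_k,f_k(z))$ with $k\in S$. Define

$$\psi_T=\prod_{k\in S}\big(1-R^{(k)}_{z_kf_k(z)}\big)\psi,\qquad w(S)=\mathbb E\,\|\psi_T\|^2,$$

where the superscript labels the copy acted on. The vector $\psi_T$ depends on $z$ only through $T$. Also $w(\emptyset)=1$, and $w$ cannot increase as $S$ grows. For the full set, $w$ is the expectation in $\psi$ of the operator in Eq. (5). Suppose that this exceeds $1/4$, so that $w(S)>1/4$ for all $S$.

Let $|S|=m\le354$. Since the components of $z$ are independent, the mutual informations satisfy

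$$\sum_{k\notin S}I(z_k;T)\le I(z_{S^c};T)=I(z_{S^c};f_S(z)\mid z_S)\le m\ln4.$$

Some $k\notin S$ therefore has $I(z_k;T)\le354\ln4/(N-354)<1/512$. Let $d(T)$ be the total variation distance between the distribution of $z_k$ given $T$ and the uniform distribution. Pinsker's inequality states that relative entropy is at least twice the squared variation distance [Cover, 2006]. It gives $2\,\mathbb E\,d^2\le1/512$, and hence $\mathbb E\,d\le1/32$.

Put $g_T(j)=\min_s\langle\psi_T|R^{(k)}_{js}|\psi_T\rangle\ge0$. By Eq. (3), $\sum_jg_T(j)\ge\|\psi_T\|^2/32$. Given $T$, each value of $z_k$ has probability at least $\max\{0,\frac14-d(T)\}$. Thus

$$
\begin{aligned}
w(S)-w(S\cup\{k\})&=\mathbb E\,\langle\psi_T|R^{(k)}_{z_kf_k(z)}|\psi_T\rangle\ \ge\ \mathbb E\,g_T(z_k)\\
&\ge\frac1{32}\,\mathbb E\Big[\big(\tfrac14-d(T)\big)\|\psi_T\|^2\Big]\\
&\ge\frac1{32}\Big(\frac{w(S)}4-\frac1{32}\Big)\ \ge\ \frac{w(S)}{256}.
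\end{aligned}
$$

The last line uses $\|\psi_T\|\le1$ and $w(S)>1/4$. Starting from the empty set, $355$ such steps give $w\le e^{-355/256}$. This is less than $1/4$, since $355/256>1.3867>\ln4$. The contradiction proves Eq. (5).

**Alice's measurements.** *If $\Pi_1,\dots,\Pi_n$ are projectors whose average $\bar\Pi$ has norm at most $1/4$, there are operators $E_i\ge0$ with $\sum_iE_i=1$ and $E_i\Pi_i=0$.*

Let $Q_i=1-\Pi_i$, and define a linear map on Hermitian operators by

$$\mathcal D(M)=M-\frac1n\sum_iQ_iMQ_i=\bar\Pi M+M\bar\Pi-\frac1n\sum_i\Pi_iM\Pi_i.$$

The final average lies between $-\|M\|\bar\Pi$ and $\|M\|\bar\Pi$. Hence $\|\mathcal D(M)\|\le\frac34\|M\|$, while $\mathcal D(1)=\bar\Pi$. The series $M=\sum_{l\ge0}\mathcal D^l(1)$ converges, and

$$\|M-1\|\le\frac14\sum_{l\ge0}\Big(\frac34\Big)^l=1.$$

So $M\ge0$ and $M-\mathcal D(M)=1$. The operators $E_i=Q_iMQ_i/n$ have the required properties.

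Apply this to the projectors in Eq. (5). For each $f$, Alice obtains a generalized measurement $\{E^f_a\}$, with outcomes $a\in\Omega$, such that $E^f_z\,\Pi(z,f(z))=0$. Her settings are the functions $f$. By Eq. (4),

$$\operatorname{Tr}\big[(E^f_z\otimes\Gamma(z,f(z)))\,\rho_N\big]=0\quad\text{for all }f,z.\tag{6}$$

For settings $f$ and $z$, call the event "$a=z$ and $c=f(z)$" a *coincidence*. Equation (6) says that quantum mechanics never produces one.

In contrast, every deterministic local strategy produces a coincidence for some pair of settings. Give Alice the setting $f$ that equals Charlie's actual response function, and let $a$ be her response. Give Charlie the setting $z=a$. Then $a=z$ and $c=f(z)$.

**Bob's measurements.** The absence of coincidences is a statement about Alice and Charlie, which a finite-speed theory is free to deny when they are disconnected. The PPT property converts it into two statements involving Bob.

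Write $E=E^f_z$ and $\Gamma=\Gamma(z,f(z))$. Equation (6) is equivalent to $\operatorname{Tr}[(E\otimes\Gamma^T)\rho_N^{T_C}]=0$. Both factors are positive, so their product vanishes. Taking the partial transpose of this product gives

$$(E\otimes1)\,\rho_N\,(1\otimes\Gamma)=0.\tag{7}$$

(This manipulation is familiar from the study of low-rank PPT states [Horodecki, 2000].)

Now let Bob hold a purification of $\rho_N$, which takes one six-level system per copy. Explicitly, write $\rho_N=VV^\dagger$ and $|\Psi\rangle=\sum_lV|l\rangle\otimes|l\rangle_B$. An outcome with operator $F$ on Alice's and Charlie's systems leaves Bob in the unnormalized state $\beta(F)=(V^\dagger FV)^T$. By Eq. (7),

$$\beta(1\otimes\Gamma)\,\beta(E\otimes1)=\big[V^\dagger(E\otimes1)\rho_N(1\otimes\Gamma)V\big]^T=0.\tag{8}$$

The two halves of a coincidence thus leave Bob in orthogonal states.

Bob's settings are pairs $y=(z,c)\in\Omega^2$. He measures the projector onto the range of $\beta(1\otimes\Gamma(z,c))$, recording $b=1$ if it is found and $b=0$ otherwise. His setting is *matched* to $f$ and $z$ if $y=(z,f(z))$. For matched settings, $|\Psi\rangle$ obeys two selection rules:

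- **Rule AB.** The outcomes $a=z$ and $b=1$ never occur together.
- **Rule BC.** The outcomes $c=f(z)$ and $b=0$ never occur together.

The first follows from Eq. (8), and the second from the definition of Bob's projector. Since $b$ is either $0$ or $1$, *any run with matched settings and a coincidence breaks one of the two rules.*

**The main result.** One can make coincidences almost certain for local strategies by using $r$ blocks at once. Settings and outcomes are then $r$-tuples. A coincidence, or a broken rule, now means one in at least one block.

The parallel repetition theorem [Raz, 1998] applies to any finite two-player game that local strategies cannot win with certainty. It provides $\theta<1$ such that they win all of $r$ independently posed simultaneous rounds with probability at most $\theta^r$. Apply it to the game of avoiding a coincidence, with $f$ and $z$ independent and uniform. Given $0<\varepsilon<1$, choose $r$ with $\theta^r\le\varepsilon$. Then

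$$\Pr(\text{coincidence})\ge1-\varepsilon\quad\text{for every local AC correlation.}\tag{9}$$

Let $e_{AB}$ and $e_{BC}$ be the probabilities that the respective rules are broken, with uniform settings for Alice and Charlie and the matched setting for Bob. For a non-signaling correlation, these depend only on the AB and BC statistics, respectively.

**Theorem 1.** *The state $|\Psi\rangle^{\otimes r}$ with the above measurements gives $e_{AB}=e_{BC}=0$. Every non-signaling correlation with the same sets of settings and outcomes satisfies*

$$e_{AB}+e_{BC}\ \ge\ (1-\varepsilon)\,p,\tag{10}$$

*where $p$ is the local fraction of its AC correlation.*

The first statement has been shown. For the second, the AC correlation does not depend on Bob's setting, and by Eq. (9) it gives a coincidence with probability at least $(1-\varepsilon)p$. With Bob's setting matched, each coincidence breaks a rule, which proves Eq. (10).

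The coefficient of $p$ could not exceed $1$ in any such inequality. A deterministic local model in which Bob always records $0$ has $p=1$, $e_{AB}=0$ and $e_{BC}\le1$.

**Corollary 1 (transitivity).** *There is a three-party quantum correlation in which all three pairs are fully nonlocal, and in which the statistics of any two pairs force the third pair to be fully nonlocal in every non-signaling extension.*

To see this, let the parties share three independent copies of the whole arrangement, with each party taking Bob's role in one copy. Single out any party, and consider a non-signaling correlation that has the quantum statistics on the two pairs containing that party. Keep the copy in which this party plays Bob, fixing the settings and discarding the outcomes of the other two copies. This preserves non-signaling and cannot decrease a local fraction. The result has $e_{AB}=e_{BC}=0$, so the remaining pair has $p=0$ by Eq. (10). The argument applies in particular to the quantum correlation itself, so all three of its pairs are fully nonlocal.

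Equations (6) and (9) also give a result about two parties alone.

**Corollary 2.** *For every $\varepsilon>0$, there is a finite two-player game that is won with certainty using a PPT state, but with probability at most $\varepsilon$ by local strategies.*

## VI. Implications for the Collapse of the Wave Function

Now let the state and measurements of Theorem 1 be described by a theory of the kind defined in Section II. Alice and Charlie choose their settings simultaneously, a distance $L$ apart.

**Theorem 2.**

*(i) Assume finite speed and finite response time, with $L>v\tau$. Let Alice and Charlie use uniformly random settings, and let Bob make the matched measurement anywhere, at any time after they finish. Then Rule AB or Rule BC is broken with probability at least $1-\varepsilon$.*

*(ii) Assume finite speed $v>c_0$ and finite response time. Suppose that each rule holds whenever its two measurements are connected and the third station is idle. Then Bob can send a bit faster than light in one run. One value of the bit is received without error, and the other with error probability at most $\varepsilon$.*

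*(iii) Assume finite speed only. Let Bob measure after Alice and Charlie have finished, and at least $L/v$ after their uniformly random choices. If both rules hold, then for every $t<L/v$ the probability that Alice and Charlie both have outcomes within time $t$ is at most $\varepsilon$.*

For (i), Bob's choice comes too late to affect $a$ or $c$, so the AC correlation is local. By Eq. (9) there is a coincidence with probability at least $1-\varepsilon$, and in that case any outcome for Bob breaks a rule.

No assumption about signaling enters here. Bob may lie deep inside the future light cones of both measurements, and the field at his station may carry complete information about both. The two regions of collapse have already made records that no later motion of the domain can reconcile. Moreover, if the finite-speed mechanism acts in only a fraction $p$ of the runs, selected independently of the settings, the same argument gives a failure probability of at least $(1-\varepsilon)p$.

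For (ii), take $L>v\tau$, and place Bob at a distance $D$ from each of the others. He makes his choice at time $0$, and they make theirs at time $\tau+D/v$. His measurement is then connected to each of theirs.

If Bob is idle, the AC correlation is local. Since Eq. (9) is an average over settings, there is a particular pair of settings for which a coincidence has probability at least $1-\varepsilon$. Let Alice and Charlie always use this pair.

Suppose instead that Bob makes the matched measurement. Charlie's choice cannot reach Alice's record or Bob's. For each $\lambda$, the outcomes $a$ and $b$ are therefore the same as if Charlie were idle, and Rule AB holds with probability one. In the same way, Rule BC holds with probability one. There is then no coincidence.

Charlie sends his outcome to Alice by light. By checking for a coincidence, she learns whether Bob measured, no later than the time $2\tau+D/v+L/c_0$. For large $D$ this is earlier than $D/c_0$, and the speed of the message approaches $v$.

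For (iii), define a local strategy by reading each of the two detectors at time $t$, and substituting a fixed outcome if it has not yet responded. Since the rules hold, any run in which both have responded is free of coincidences. By Eq. (9), such runs have probability at most $\varepsilon$.

Kadin [2006] estimated that a wave spread over 30 cm would take 1 ns to collapse, and noted the difficulty of defining when a measurement begins. Part (iii) makes $L/v$ a lower bound for this state, valid for every self-interaction, with the clock started by the choice of settings. A theory that accepts this delay relies on the collapse-locality loophole [Kent, 2005], which is a subject of experiment [Agüero, 2026].

## VII. Discussion and Conclusions

The CQD picture sought a collapse that is continuous in spacetime and consistent with both relativity and the quantum formalism. Theorem 2 shows that no choice of nonlinear interaction can achieve this with detectors of fixed response time. A theory with definite outcomes and freely chosen settings must allow influences of unbounded speed, delay its outcomes by a time that grows with distance, or break a selection rule between two measurements that have had unlimited time to communicate.

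This goes beyond the inequalities reviewed in Section III in three ways. It constrains the observed correlation of the disconnected pair, without conditioning on any other outcome, and so applies when the third party measures last. It uses only vanishing two-party probabilities. And it excludes every nonzero local fraction. All three features are present with a single block; repetition serves only to bring the probability of failure close to one.

The construction is a proof of principle. One block gives Alice and Charlie $2^{19}$ qubits each, and the number of Alice's settings is doubly exponential in $N$. The constants have not been optimized, and no useful tolerance to noise on individual copies is claimed. For an experiment, the cluster states of Li *et al.* [2026] remain far more practical. The argument also does not address the rotating spin fields of the CQD picture, or the collapse of a single particle. It would be of interest to find the smallest system with transitive nonlocality, and to learn whether one photon shared among several detectors already rules out a finite speed of collapse.
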